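\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
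\newcommand{\pr}{\operatorname{pr}}
\title[Area-minimizing conifolds]{Area-minimizing conifolds: a flat singular point of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a 4-dimensional area-minimizing integral current in Euclidean $\R^8$ with an isolated singular point whose tangent cone is a plane of multiplicity two. The rescalings converge to this plane at the rate $|\log r|^{-1/2}$. Thus flat singular points of singularity degree one exist, and power decay to a tangent plane fails in all dimensions and codimensions $\geq 4$.

The submanifold is obtained by solving a scalar equation in weighted spaces, at an exceptional weight of the Laplace operator. We prove that it minimizes area by constructing a calibration with variable coefficients.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}
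Let $T$ be an $m$-dimensional area-minimizing integral current in $\R^{m+n}$. An interior singular point of $T$ is \textit{flat} if some tangent cone there is a plane, necessarily of multiplicity at least two. Such points occur only when $n\geq 2$, and they are the main difficulty in Almgren's regularity theory \cite{almgren}.

From the point of view of Calibrated Geometry the standard examples are the branch points of complex varieties. There the rescalings of $T$ approach the tangent plane like a positive power of the radius.

From the point of view of Geometric Measure Theory the question is whether this is always so. For $m=2$ it is, by White \cite{white}; this is a starting point for Chang's description of two-dimensional singularities \cite{chang}. In higher dimensions De Lellis and Skorobogatova \cite{ds} attach to each flat singular point a \textit{singularity degree} $I\geq 1$. They prove that if $I>1$ then the tangent plane is unique and is approached at a power rate. The points with $I=1$ need a separate theory: De Lellis, Minter and Skorobogatova \cite{dms} show that they form an $\mathcal{H}^{m-2}$-null set. Krummel and Wickramasekera \cite{kw} independently prove power decay at $\mathcal{H}^{m-2}$-almost every flat singular point. These results bound the size of the exceptional set but do not decide whether it is empty. To our knowledge no point of degree one has been exhibited before.

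The goal of this paper is to construct one. Our main result, Theorem \ref{thm:main}, gives an area-minimizing submanifold of $\C^4$ of the form
\begin{equation}\label{eq:M}
M=\{(p_1^2,\ p_2^2,\ a\,p_1p_2,\ a\,p_1\bar p_2)\},\qquad a=a(|p_1|,|p_2|)\sim\sqrt{\frac{\pi}{\log(1/r)}},
\end{equation}
where $r$ is the distance from the origin. It is smooth and embedded away from the origin, where its tangent cone is twice $\C^2\times\{0\}$. The ambient metric is Euclidean.

Logarithmic convergence is known for certain non-planar cones of multiplicity one. The mechanism is due to Adams and Simon \cite{adamssimon}; see Chen and Lien \cite{chenlien} for special Lagrangian examples. Other constructions of singularities with prescribed non-planar tangent cones include \cite{chs}, \cite{dimlergaia} and \cite{ye}. The Adams--Simon construction uses graphs over a fixed smooth link. In our case the link collapses onto a branched double cover of $S^3$, and its curvature blows up.

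Our construction has features in common with Pacini's deformation theory of special Lagrangian conifolds \cite{pacini}, which builds on Joyce \cite{joyce}. There one uses symplectic coordinates to reduce the problem to a scalar equation modelled on the Laplace operator. One then works in weighted spaces on a manifold with a small and a large conical end. The cokernel produced by the exceptional weights is cancelled by allowing the cone to move. We use weighted spaces in a similar way, although $M$ is not Lagrangian and our scalar equation comes from a torus symmetry. Our coordinates are two moment maps, and the parameter of the cone is the constant $a$ in Equation \ref{eq:M}. This parameter does not come from an ambient symmetry, and the cones with $a$ constant are not minimal. We cancel the resulting error by letting $a$ vary with the scale, and this produces the logarithm.

Proving that $M$ minimizes area requires a second construction. We start from a constant calibration $\varphi$, a torus form in the sense of \cite{morgan}, \cite{dhm}, which almost calibrates $M$. We correct it to first order along $M$, as in the classical field theories of the Calculus of Variations. The errors are absorbed by a Hardy inequality, which we write as a pointwise inequality for an exact form so that it applies to arbitrary competitors.

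The paper is organized as follows. Section \ref{s:geometry} introduces the model cone and the form $\varphi$. Section \ref{s:setup} derives the scalar equation, which is solved in Section \ref{s:laplace}. Section \ref{s:hardy} proves the Hardy inequality and Section \ref{s:calibration} builds the calibration. The main theorem is stated and proved in Section \ref{s:main}.

\

\textbf{Important remark:} Our construction depends on a large constant $b_*$, and $a$ is uniformly small when $b_*$ is large. Constants denoted $c$, $C$, or implicit in $\lesssim$, $\approx$, $O(\cdot)$, never depend on $b_*$.

\section{Geometry of the model cone}\label{s:geometry}

\subsection{The cone}\label{ss:cone}
We use coordinates $(z_1,z_2,w_1,w_2)$ on $\C^4$ and write $z_j=r_je^{2i\theta_j}$, $r=|z|$, $\rho=|w|$. We also use a second copy of $\C^4$, the \textit{model space}, with coordinates $(z,y)$ and radius $R=|(z,y)|$. The two will be related by $w=ay$.

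\begin{definition}
The \textit{model cone} is
$$\cone:=\{(z,y)=(p_1^2,p_2^2,p_1p_2,p_1\bar p_2):p\in\C^2\setminus\{0\}\}.$$
We set $F_1:=y_1^2-z_1z_2$ and $F_2:=y_2^2-z_1\bar z_2$.
\end{definition}

The cone is invariant under the torus $T^2$ which rotates $p_1$ and $p_2$, under complex conjugation, and under the involutions
$$\iota(z,y):=(z_1,\bar z_2,y_2,y_1),\qquad \jmath(z,y):=(z_2,z_1,y_1,\bar y_2).$$
Away from the origin, the common zero set of $F_1,F_2$ is $\cone\cup\cone'$, where $\cone'$ is the image of $\cone$ under $y_2\mapsto-y_2$. The two cones meet along the \textit{branch planes} $\{z_1z_2=0,\ y=0\}$.

Where $z_2\neq0$ we define $v,\zeta\in\C$, up to a common sign, and $\Gamma\in\C$ by
$$y_1=\frac{e^{i\theta_2}}{\sqrt2}(v+i\zeta),\qquad y_2=\frac{e^{-i\theta_2}}{\sqrt2}(v-i\zeta),\qquad \Gamma:=z_1-\frac{v^2}{2r_2}.$$
There $\cone=\{\Gamma=\zeta=0\}$, with coordinates $(v,z_2)$. Using $\jmath$ we see that $\cone$ is smooth and embedded, with link $\R P^3$. Notice that
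\begin{equation}\label{eq:Fpm}
\begin{aligned}
F_+&:=e^{-2i\theta_2}F_1+e^{2i\theta_2}F_2=-2r_2\Gamma-\zeta^2,\\
F_-&:=e^{-2i\theta_2}F_1-e^{2i\theta_2}F_2=2iv\zeta.
\end{aligned}
\end{equation}

\subsection{An approximate calibration}\label{ss:phi}
For a complex covector $\gamma$ set $\varpi_\gamma:=\frac i2\gamma\wedge\bar\gamma$. Let $\omega_j:=\varpi_{dz_j}$, $\eta_j:=\varpi_{dw_j}$, $\vol:=\omega_1\wedge\omega_2$ and
$$\Omega_1:=\omega_1+\eta_1+\eta_2,\qquad\Omega_2:=\omega_2+\eta_1-\eta_2.$$
Thus $\Omega_1$ is the K\"ahler form of $\{z_2=0\}$ in the coordinates $(z_1,w_1,w_2)$, and $\Omega_2$ is that of $\{z_1=0\}$ in the coordinates $(z_2,w_1,\bar w_2)$. Set
$$\varphi:=\Omega_1\wedge\Omega_2=\vol+(\omega_1+\omega_2)\wedge\eta_1+(\omega_2-\omega_1)\wedge\eta_2 .$$
Then $\iota^*\varphi=-\varphi$ and $\jmath^*\varphi=\varphi$.

Let $\pr_k$ be the projection onto the coordinates $(z,w_k)$, and let $\varphi_k$ be the restriction of $\varphi$ to this $\C^3$. The form $\varphi_1$ is the K\"ahler calibration. The form $\varphi_2$ is minus the K\"ahler calibration in the coordinates $(z_1,\bar z_2,w_2)$.

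For a simple 4-vector $\xi$ let $\xi\llcorner\varpi_\gamma$ be the 2-vector defined by $\beta(\xi\llcorner\varpi_\gamma)=(\beta\wedge\varpi_\gamma)(\xi)$. It is simple and lies in $\ker\gamma$.

\begin{definition}
The \textit{defect} of a simple 4-vector $\xi$ is $e(\xi):=|\xi|-\varphi(\xi)$. We let $e'(\xi)$ denote the sum of the four quantities
$$|\pr_k\xi|-\varphi_k(\pr_k\xi)\quad(k=1,2),\qquad |\xi\llcorner\omega_j|-\Omega_{3-j}(\xi\llcorner\omega_j)\quad(j=1,2).$$
These are non-negative by Wirtinger's inequality. A \textit{shear} is a linear map
$$(z,w)\mapsto(z,\ w_1+c_1z_1+c_2z_2,\ w_2+c_3z_1+c_4\bar z_2).$$
\end{definition}

\begin{lemma}\label{l:defect}
We have $0\leq e'\leq4e$. If $\Xi$ is a shear with bounded coefficients then $e'(\Xi\xi)\lesssim e(\xi)$.
\end{lemma}
\begin{proof}
We use the argument of the torus lemma \cite{morgan}. Let $\varpi$ be the area form of a 2-plane and $\pr$ the projection onto its orthogonal complement. If $t_1,t_2$ are the principal angles between this plane and $\xi$, then
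\begin{equation}\label{eq:torus}
|\xi\llcorner\varpi|+|\pr\xi|=(\cos t_1\cos t_2+\sin t_1\sin t_2)|\xi|\leq|\xi|.
\end{equation}
For each $\varpi\in\{\eta_1,\eta_2,\omega_1,\omega_2\}$ we can write $\varphi=\varpi\wedge\beta+\beta'$, where $\beta,\beta'$ are forms of comass one on the complement. Thus
$$e(\xi)\geq\big(|\xi\llcorner\varpi|-\beta(\xi\llcorner\varpi)\big)+\big(|\pr\xi|-\beta'(\pr\xi)\big),$$
so each of the four quantities is at most $e$.

For a K\"ahler form $\Omega$ with complex structure $J$ and orthonormal $e_1,e_2$,
\begin{equation}\label{eq:wirtinger}
2(1-\Omega(e_1,e_2))=|e_1+Je_2|^2 .
\end{equation}
Hence the Wirtinger defect of a unit simple 2-vector is comparable to its squared distance from the complex lines. Taking orthogonal complements gives the analogous statement for 4-vectors in $\C^3$. A shear induces a complex linear isomorphism in each of our four situations, so $e'(\Xi\xi)\approx e'(\xi)$.
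\end{proof}

\begin{definition}\label{def:slices}
Fix $\xi$. We consider two kinds of \textit{slices} $\sigma$.
\begin{enumerate}
\item $\sigma=\xi\llcorner\varpi_\gamma$ with $\gamma=dz_j$. Here $\ker\gamma$ has the complex structure of $\Omega_{3-j}$.
\item $\sigma=(\pr_1\xi)\llcorner\varpi_\gamma$, where $\gamma$ is any $(1,0)$-form on $\C^3$.
\end{enumerate}
Write $\sigma=|\sigma|e_1\wedge e_2$ with $e_1,e_2$ orthonormal. For a complex covector $\alpha$ set
$$\|\alpha\|_\gamma^2:=|\sigma|\,(|\alpha(e_1)|^2+|\alpha(e_2)|^2).$$
For the first kind we write $\|\alpha\|_j$.
\end{definition}

\begin{lemma}\label{l:slices}
We have $\|\bar\alpha\|_\gamma=\|\alpha\|_\gamma$ and $|(\alpha\wedge\alpha'\wedge\varpi_\gamma)(\xi)|\leq\|\alpha\|_\gamma\|\alpha'\|_\gamma$. If $\alpha$ has type $(1,0)$ then
\begin{equation}\label{eq:slices}
0\leq\|\alpha\|_\gamma^2\leq2(\varpi_\alpha\wedge\varpi_\gamma)(\xi)+C|\alpha\wedge\gamma|^2e'(\xi).
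\end{equation}
\end{lemma}
\begin{proof}
Only the last inequality needs proof. By scaling assume $|\varpi_\gamma|=1$. Then $|\sigma|-\Omega(\sigma)\leq e'(\xi)$, where $\Omega$ is the K\"ahler form of $\ker\gamma$. For the first kind of slice this holds by definition. For the second it follows from Equation \ref{eq:torus} and $\varphi_1=\varpi_\gamma\wedge\Omega+\Omega^2/2$. Now use Equation \ref{eq:wirtinger} and the identity $\|\alpha\|_\gamma^2-2\varpi_\alpha(\sigma)=|\sigma||\alpha(e_1+Je_2)|^2$.
\end{proof}

\section{Setting up the deformation problem}\label{s:setup}

\subsection{Reduction to a scalar equation}
The common fixed set of $\iota$ and complex conjugation is a copy of $\R^3$. It contains the octant of points $(r_1,r_2,\rho/\sqrt2,\rho/\sqrt2)$. A surface in this octant sweeps out, under $T^2$, a 4-dimensional submanifold invariant under both involutions. Along the surface, the mean curvature vector of this submanifold therefore lies in $\R^3$.

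The two generators of $T^2$ are orthogonal there and have lengths
$$W_j:=(4r_j^2+\rho^2)^{1/2}.$$
So the submanifold is minimal iff the surface is stationary for $\int W_1W_2\,d\mathcal{H}^2$.

On the octant we use the coordinates
$$\mu_j=x_j^2:=r_j^2+\rho^2/2,\qquad b:=r_1r_2/\rho^2 .$$
They are global, because for fixed $\mu$ the function $b$ decreases from $\infty$ to $0$ as $\rho$ increases. Up to sign, $\mu_j$ is the moment map of the $j$-th circle with respect to $\Omega_j$. The level sets of $b$ correspond to the cones given by Equation \ref{eq:M} with $a^2=1/(2b)$ constant. Set
$$s_j:=\rho/W_j,\qquad\kappa:=s_1s_2\leq\frac1{4b},\qquad\vartheta_j:=\frac{\rho^2}{4x_j^2}\in(0,\tfrac12].$$

The gradient $\nabla b$ is orthogonal to $\nabla\mu_j=2r_j\partial_{r_j}+\rho\partial_\rho$. The matrix $g^{ij}:=\nabla\mu_i\cdot\nabla\mu_j$ has entries $g^{jj}=4\mu_j-\rho^2$ and $g^{12}=\rho^2$, and
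$$h:=|\nabla b|^{-2}=\frac{(r_1r_2)^2}{b^3(4r_1r_2+r^2/b)}.$$
The weighted area of a graph $b=B(\mu)$ is therefore
\begin{equation}\label{eq:area}
\int J\sqrt{1+q}\,d\mu_1d\mu_2,\qquad J:=(1-\kappa^2)^{-1/2},\quad q:=h\,g(dB,dB).
\end{equation}
The graph meets the level sets of $b$ at the angle $\arctan\sqrt q$.

\begin{prop}\label{prop:equation}
The graph $b=B(\mu)$ defines a minimal submanifold iff
\begin{equation}\label{eq:main}
L_BB=-f_0+Q,
\end{equation}
where all coefficients are evaluated at $b=B$ and
\begin{align*}
L_B&:=\sum_j\Big((1-\vartheta_j)\partial_{x_j}^2+\frac{2+\vartheta_j}{x_j}\partial_{x_j}\Big),\qquad f_0:=\frac{4+2s_1^2+2s_2^2}{16r_1r_2+4r^2/b},\\
Q&:=-2\rho^2B_{\mu_1\mu_2}-\frac{\kappa^2(s_1^2-s_2^2)}{1-\kappa^2}(B_{\mu_1}-B_{\mu_2})-qf_0\\
&\qquad+\frac{g(dq,dB)}{2(1+q)}+\Big(\frac{(hg)_b}{2h}-\frac{(Jhg)_b}{Jh}\Big)(dB,dB).
\end{align*}
\end{prop}
\begin{proof}
Multiply the Euler--Lagrange equation of \ref{eq:area} by $\sqrt{1+q}/(Jh)$. Two coefficients need to be computed.

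The coefficient of $B_{\mu_j}$ is the divergence of $\nabla\mu_j$ along a level set of $b$, with respect to the measure
$$Jh\,d\mu_1d\mu_2=Jb^{-3}(r_1r_2)^2dr_1dr_2.$$
It equals $6+\nabla\mu_j\cdot\nabla\log J$. Moreover $\nabla\mu_1\cdot\nabla\log\kappa=s_1^2-s_2^2=-\nabla\mu_2\cdot\nabla\log\kappa$. The operator $\sum_j(g^{jj}\partial_{\mu_j}^2+6\partial_{\mu_j})$ is $L_B$.

The remaining coefficient is $J_b/(Jh)$. At fixed $\mu$,
$$\frac{d\log\kappa}{d\log\rho^2}=1+\frac{s_1^2+s_2^2}2,\qquad\frac{d\log b}{d\log\rho^2}=-\frac{\rho^2}{4b^2h}.$$
This gives $J_b/(Jh)=-f_0$.
\end{proof}

\begin{remark}
As $b\to\infty$, Equation \ref{eq:main} formally becomes $\Delta B=-1/(4x_1x_2)$ on $\R^3\times\R^3$. The right hand side has homogeneity $-2$, which corresponds to the exceptional weight $0$. It has non-zero mean on the link, so there is no solution of homogeneity $0$ and $B$ must grow logarithmically.
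\end{remark}

\subsection{Weighted spaces}
We regard functions of $x=(x_1,x_2)$ as $O(6)\times O(6)$-invariant functions of $X=(X_1,X_2)\in\R^{12}\setminus\{0\}$, with $x_j=|X_j|$. Set
$$b_0:=b_*+\log\Big(1+\frac1{|x|}\Big),\qquad\lambda_0:=\frac{\min x_j}{|x|},\qquad\lambda:=\lambda_0+\frac1{b_0},\qquad\ell:=\lambda|x|.$$
The length $\ell$ is the natural local scale. Let $|u|_k(X)$ denote the $C^{k,1/2}$ norm of $u(X+\ell(X)\,\cdot)$ on the ball of radius $1/10$, and set $[u](X):=|u-u(X)|_2(X)$.

\begin{definition}
Given constants $0<c_0<C_0$ and a large constant $K$, let $\K$ be the set of invariant functions $B$ satisfying
$$c_0\log^+\frac1{|x|}\leq B-b_*\leq C_0\log\Big(1+\frac1{|x|}\Big),\qquad[B]\leq K\sqrt\lambda .$$
This set is non-empty, convex, and compact in $C^2_{loc}$.
\end{definition}

We will choose $c_0,C_0$, then $K$, then $b_*$. Until $K$ is fixed, implicit constants do not depend on it.

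\begin{lemma}\label{l:coefficients}
Let $B\in\K$ and let $b_*$ be sufficiently large.
\begin{enumerate}
\item $L_B$ defines a uniformly elliptic operator on $\R^{12}\setminus\{0\}$. On each rescaled ball its coefficients are bounded in $C^{0,1/2}$. Also $\vartheta_j\lesssim(b_0\lambda)^{-1}$.
\item There are absolute constants such that $c_1|x|^{-2}\leq f_0\leq C_1/(x_1x_2)$. Also $f_0\approx|f_0|_0\approx\lambda\ell^{-2}$.
\item $|Q|_0\lesssim K^3b_0^{-1/2}\lambda\ell^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $b=B\approx b_0$. Set $k_j:=r_{3-j}/(2b)$ and $l_j:=r_j+k_j$. Then
$$r_j=\frac{x_j^2}{l_j},\qquad l_j=\frac{k_j+(k_j^2+4x_j^2)^{1/2}}2,\qquad\vartheta_j=\frac{k_j}{2l_j},\qquad s_j^2=\frac{\vartheta_j}{1-\vartheta_j}.$$
If, say, $x_1\leq x_2$ then $l_1\approx\ell$ and $l_2\approx r_2\approx|x|$. By the Implicit Function Theorem $l_1,l_2$ are smooth functions of $(X,b)$, whose logarithms have bounded derivatives of all orders with respect to $\ell\partial_X$ and $b\partial_b$. Also $[\log B]\lesssim1$ for $b_*$ large. Since
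$$L_B=\sum_j\big((1-\vartheta_j)\Delta_{X_j}-3l_j^{-2}X_j\cdot\nabla_{X_j}\big),\qquad f_0\approx(l_1l_2)^{-1},$$
statements (1) and (2) follow.

The same formulas give, in the scaled norms, $\rho^2/(x_1x_2)=O(b^{-1})$, $h=O(\ell|x|b^{-3})$ and $b\,\partial_b\log h=O(1)$. In particular
\begin{equation}\label{eq:q}
|q|_1\lesssim K^2b^{-3}.
\end{equation}
After division by $\lambda\ell^{-2}$, the five terms of $Q$ are thus bounded by constant multiples of
$$Kb^{-1}\lambda^{-1/2},\quad Kb^{-2}\lambda^{-1/2},\quad K^2b^{-3},\quad K^3b^{-3}\lambda^{-1/2},\quad K^2b^{-1}.$$
For the second term we use that $x_j^{-1}\partial_{x_j}B$ is controlled by the Hessian of $B$. Since $\lambda\gtrsim1/b$, statement (3) follows.
\end{proof}

\section{The Laplace operator and the minimal conifold}\label{s:laplace}

\subsection{The linear problem}
Within distance $|x|/b_0$ of the axes, $L_B$ is not a small perturbation of the Laplace operator of $\R^3\times\R^3$. The following estimate is nonetheless uniform.

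\begin{prop}\label{prop:linear}
One can choose $c_0$, $C_0$ and $K$ so that the following holds for all large $b_*$. Let $\chi_0(|x|)$ be a cut-off function equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Given $B\in\K$, set $f:=\chi_0(f_0-Q)$. Then $L_B\beta=-f$ has a unique solution which is $O(\log(1+1/|x|))$, and $b_*+\beta\in\K$.
\end{prop}
\begin{proof}
For $b_*$ large Lemma \ref{l:coefficients} gives $|Q|\leq f_0/2$ and $|f|_0\lesssim\lambda\ell^{-2}$. Write $L:=L_B$.

\textit{Step 1: barriers.} Let $t:=x_1+x_2$ and $G(t):=\log(1+1/t)$. Using $0<G''\leq2|G'|/t$ and $t^2\geq4x_1x_2$ we find
$$LG\leq-\frac1{(1+t)x_1x_2}.$$
A $C^2$ function cannot touch $G$ from below on $\{x_1x_2=0\}$, so $G$ can be used as an upper barrier. Direct computation also gives $L|x|^{-1}<0$ and $L\log|x|\leq6|x|^{-2}$.

Solve the Dirichlet problem with zero boundary values on an exhaustion by annuli. In the limit we obtain an invariant solution with $0\leq\beta\leq C_0G$. Comparison with small multiples of $|x|^{-1}$ proves uniqueness. Comparison with $c_0\log(1/|x|)-\delta|x|^{-1}$ on $\{|x|\leq1\}$, as $\delta\to0$, proves the lower bound. The constants $c_0,C_0$ depend only on $c_1,C_1$.

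\textit{Step 2: away from the axes.} For $\epsilon\in(0,1/4]$ set
$$m_\epsilon:=\max(1,|x|^{-\epsilon}),\qquad D:=\sup\frac{[\beta]}{m_\epsilon\sqrt\lambda}.$$
By Step 1 and the Schauder estimates $D$ is finite. We will bound it independently of $\epsilon$ and $K$.

Regard $\beta$ as an invariant function on $\R^3\times\R^3$. There
\begin{equation}\label{eq:R6}
\Delta\beta=-f+\sum_j\vartheta_j(\partial_{x_j}^2-x_j^{-1}\partial_{x_j})\beta .
\end{equation}
The first term on the right is $O(\lambda_0^{-3/2}|x|^{-2})$. The second is $O(Dm_\epsilon b_0^{-1}\lambda_0^{-5/2}|x|^{-2})$. By the growth bounds of Step 1, Equation \ref{eq:R6} holds across the origin and $\beta$ is the Newtonian potential of the right hand side.

Let $-1<\gamma<1$, and let $m>0$ satisfy $m(t)/m(t')\lesssim\max(t/t',t'/t)^{1/2}$. Then
$$\int_{\R^6}|X-Y|^{-5}\lambda_0(Y)^{\gamma-2}|Y|^{-2}m(|Y|)\,dY\lesssim m(|X|)\lambda_0(X)^{\gamma-1}|X|^{-1}.$$
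The regions $|Y|\leq|X|/2$ and $|Y|\geq2|X|$ are handled in polar coordinates. In the remaining region, integration in the three directions parallel to an axis reduces the claim to
$$\int_{\R^3}|X_1-Y_1|^{-2}|Y_1|^{\gamma-2}dY_1=C|X_1|^{\gamma-1}.$$
Taking $\gamma=\pm1/2$ we obtain
\begin{equation}\label{eq:gradient}
|x||\nabla\beta|\lesssim\lambda_0^{-1/2}+Dm_\epsilon b_0^{-1}\lambda_0^{-3/2}.
\end{equation}
Let $\Lambda$ be a large constant. Where $b_0\lambda_0\geq\Lambda/4$, Equation \ref{eq:gradient} and the Schauder estimates give $[\beta]\lesssim m_\epsilon\sqrt\lambda\,(1+D/\Lambda)$.

\textit{Step 3: near the axes.} Let $x^0$ satisfy $x^0_1\leq d/4$, where $d:=\Lambda|x^0|/b_0(x^0)$. Consider the box
$$x_1\leq d,\qquad|x_2-x_2^0|\leq d\log\Lambda.$$
For $b_*$ large it is small compared to $|x^0|$. Let $\beta^0:=\beta(d,x_2^0)$, and measure $\beta-\beta^0$ in units of $m_\epsilon b_0^{-1/2}$.

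On the side $x_1=d$, Equation \ref{eq:gradient} bounds this difference by $C(\Lambda^{1/2}+D\Lambda^{-1/2})\log\Lambda$. On the two ends, the definition of $D$ gives the same bound plus $CD\Lambda^{1/2}$.

The function
$$(2-x_1^2/d^2)\cosh((x_2-x_2^0)/d)$$
is a positive supersolution on the box, because $L(x_1^2)=6$. It is at least $\Lambda/2$ on the ends. The term $f$ is controlled by the barrier $C(d-x_1)/|x^0|$. The maximum principle now shows that, for $|x_2-x_2^0|\leq d$,
$$|\beta-\beta^0|\leq m_\epsilon b_0^{-1/2}\big(C_\Lambda+CD\Lambda^{-1/2}\log\Lambda\big).$$
The other axis is treated in the same way.

Since $b_0^{-1/2}\leq\sqrt\lambda$, the Schauder estimates and Step 2 give
$$D\leq C_\Lambda+CD\Lambda^{-1/2}\log\Lambda.$$
Fix $\Lambda$ so that the last term can be absorbed, and let $\epsilon\to0$. This determines $K$.
\end{proof}

\subsection{The minimal conifold}
From now on $K$ is fixed. On $\cone$ we write $\lambda:=\min r_j/R+a^2$, which is comparable to the previous $\lambda$. Estimates stated ``at $R=1$'' are to be read after dilating the given point to the unit sphere.

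\begin{theorem}\label{thm:minimal}
For $b_*$ large there is a positive $C^2$ function $a$ on $\cone\cap\{R<1\}$ such that
$$M:=\{(z,ay):(z,y)\in\cone,\ R<1\}$$
is an embedded real analytic minimal submanifold. Let $a_0(R)$ be the restriction of $a$ to a ray with $r_1=r_2$. For $R<3/4$ the following hold.
\begin{enumerate}
\item $a^{-2}\approx b_*+\log(1/R)$, $|\log(a/a_0(R))|\lesssim a^2$ and $q\lesssim a^6$.
\item Where $r_1\leq r_2$ we have, at $R=1$, $|\partial_v\log a|\lesssim a^2$ and $|\partial_{z_2}\log a|\lesssim a$. The symmetric statement holds where $r_2\leq r_1$.
\item Where $\min r_j\geq cR$ we have, at $R=1$, $|\nabla^k\log a|\leq C_{k,c}\,a^2$ for all $k\geq1$.
\item $a^2\log(1/R)\to\pi$ as $R\to0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By uniqueness and compactness, the map $B\mapsto b_*+\beta$ of Proposition \ref{prop:linear} is continuous on $\K$. By the Schauder--Tychonoff theorem it has a fixed point $B$, which solves Equation \ref{eq:main} for $|x|<1$.

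To write its graph in the form \ref{eq:M} we solve
$$b=B(X(p,b)),\qquad X_j(p,b):=p_j\big(|p_j|^2+|p_{3-j}|^2/(2b)\big)^{1/2}\in\C\subset\R^6,$$
and set $a:=(2b)^{-1/2}$. Take $R=1$, $|p_1|\leq|p_2|$ and $b\approx b_0$. Then
$$|\nabla B|\lesssim\lambda^{-1/2},\qquad|\partial_{p_1}X|\lesssim\sqrt\lambda,\qquad|\partial_{p_2}X|\lesssim1,\qquad|\partial_bX|\lesssim\lambda/b.$$
So $b\mapsto B(X(p,b))$ is a contraction, its fixed point is a $C^{2,1/2}$ function of $p$, and (2) holds. The submanifold $M$ is of class $C^{2,1/2}$ and is minimal on a dense set. It is therefore minimal and analytic.

The bound on $\nabla B$ is integrable, so $B$ has bounded oscillation on dyadic annuli. With Equation \ref{eq:q} this gives (1). Statement (3) follows from interior regularity for Equation \ref{eq:main}.

For (4), integrate Equation \ref{eq:R6} over the ball of radius $t$ in $\R^6$. As $t\to0$, the terms containing $Q$ or $\vartheta_j$ contribute $o(t^4)$. Also $t^2f_0(tx)\to1/(4x_1x_2)$, with an integrable majorant. The mean of $1/(x_1x_2)$ on $S^5$ is $8/\pi$. So the spherical mean $\bar B$ satisfies $t\bar B'(t)\to-1/(2\pi)$. Hence $B\sim\log(1/|x|)/(2\pi)$.
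\end{proof}

\section{A Hardy inequality for the model cone}\label{s:hardy}

The function $a_0$ satisfies
$$a_0(t)\lesssim a_0(t')\lesssim(t'/t)\,a_0(t)\quad(t\leq t'),\qquad|ta_0'|\leq\delta_0a_0,$$
where $\delta_0\to0$ as $b_*\to\infty$. In this section we use nothing else about $M$.

Fix a point of the model space with $z_1z_2\neq0$ and $R<1/2$, and a number $a\approx a_0(R)$. Identify the tangent space with $\C^4$ via $(dz,a\,dy)$. Norms, defects and slices will refer to this identification. Let $\xi$ be a unit simple 4-vector.

\begin{definition}
We define the scale-invariant quantities
\begin{gather*}
u:=\frac{|F_1|^2+|F_2|^2}{R^4},\qquad\sZ:=a^2(\|dz_1\|_2^2+\|dz_2\|_1^2),\qquad\sY:=a^2\sum_{j,k}\|dy_k\|_j^2,\\
\sF:=\frac{a^2}{R^2}\sum_{j,k}\|dF_k\|_j^2,\qquad\sH:=a_0(r_2)^2\|d\zeta\|_2^2+a_0(r_1)^2\|\jmath^*d\zeta\|_1^2,
\end{gather*}
and set $\sD:=\sF+\sH+u(\sZ+\sY)$.
\end{definition}

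We collect some pointwise inequalities, at $R=1$. Lemma \ref{l:slices} gives
\begin{equation}\label{eq:Z}
a^2|\vol(\xi)|\leq\sZ\leq4a^2\vol(\xi)+Ce'.
\end{equation}
Since $2y_k\,dy_k=dF_k+O(r)dz$, we have
\begin{equation}\label{eq:dR}
a^2|y_k|^2\|dy_k\|_j^2+a^2\|dR\|_j^2\lesssim\sF+r^2\sZ,\qquad a^2\|du\|_j^2\lesssim u\sF+u^2r^2\sZ .
\end{equation}
Modulo $dz_2$ and $d\bar z_2$, Equation \ref{eq:Fpm} gives
$$\zeta\,dv=\frac{dF_-}{2i}-v\,d\zeta,\qquad2r_2\zeta\,dz_1=2v\zeta\,dv-2\zeta^2d\zeta-\zeta\,dF_+ .$$
Hence
\begin{equation}\label{eq:zeta}
|\zeta|(\|dv\|_2+r_2\|dz_1\|_2)\lesssim\|dF_1\|_2+\|dF_2\|_2+\|d\zeta\|_2 .
\end{equation}
Multiplying by $ar_2\lesssim a_0(r_2)$ and using Equation \ref{eq:Z}, we obtain
\begin{equation}\label{eq:zetaZ}
r_2^4|\zeta|^2\sZ\lesssim\sF+\sH+e'.
\end{equation}

\begin{prop}\label{prop:hardy}
For $b_*$ large there is a smooth 3-form $\Theta_1$ on $\{z_1z_2\neq0,\ R<1/2\}$, vanishing at the points of $\cone$, such that for all $\xi$
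$$d\Theta_1(\xi)\geq\sD-Ce'(\xi).$$
\end{prop}
\begin{proof}
Write $A\preceq A'$ if there are a 3-form $\Theta$ vanishing on $\cone$ and a constant $C$ such that $A\leq A'+d\Theta(\xi)+Ce'$ for all points and all $\xi$. Such inequalities can be added and multiplied by positive constants. We must prove $\sD\preceq0$. We compute at $R=1$.

\textit{Step 1: given $\delta>0$, we have $\sF\preceq\delta u(\sZ+\sY)$ if $\delta_0$ is small.}

We work in $\C^3$ with coordinates $(z,y_1)$. Set $R_1:=|(z,y_1)|$ and $a_1:=a_0(R_1)$. Write
$$\omega:=\omega_1+\omega_2+\varpi_{dy_1}=\varpi_{\gamma_0}+\varpi_{\gamma_1}+\varpi_{\gamma_2},\qquad\gamma_0:=R_1^{-1}\partial R_1^2,$$
for suitable $(1,0)$-forms $\gamma_1,\gamma_2$, and set $\omega^h:=\omega-\varpi_{\gamma_0}$. The Fubini--Study form $R_1^{-2}\omega^h$ is closed, and $dR_1\wedge\omega=dR_1\wedge\omega^h$.

A $(2,0)$-form on $\C^3$ contains $dy_1$ at most once. If its coefficients are bounded, its norm is thus $O(1/a_1)$. So Equation \ref{eq:slices} gives
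$$a_1^2(\|\gamma_0\|_{\gamma_1}^2+\|\gamma_0\|_{\gamma_2}^2)\leq a_1^2\omega^2(\xi)+Ce'\lesssim\sZ+\sY+e'.$$
Set
\begin{align*}
\sP&:=a_1^2R_1^{-2}(\|dF_1\|_{\gamma_1}^2+\|dF_1\|_{\gamma_2}^2),\\
\Upsilon&:=a_1^2R_1^{-3}\,dR_1\wedge\Imag(\bar F_1dF_1)\wedge\omega^h.
\end{align*}
We have $|F_1|/R_1^2\lesssim\sqrt u$, because $|F_1|\leq R_1^2$ and $u\approx1$ when $R_1$ is small. Therefore
$$|\Upsilon(\xi)|\lesssim\sqrt{u\,\sP\,(\sZ+\sY+e')}.$$

For $\omega'=\omega^h$ or $\omega'=\omega$,
$$d\big(a_1^2R_1^{-2}\Imag(\bar F_1dF_1)\wedge\omega'\big)=2a_1^2R_1^{-2}\varpi_{dF_1}\wedge\omega'+c\,\Upsilon,$$
where $c=O(\delta_0)$ in the first case and $c=O(1)$ in the second. By Equation \ref{eq:slices} the two cases yield
$$\sP\preceq C\delta_0\,u(\sZ+\sY),\qquad a_1^2R_1^{-2}\sum_j\|dF_1\|_j^2\preceq\delta u(\sZ+\sY)+C_\delta\sP .$$
Since $a\lesssim a_1/R_1$, this controls the terms of $\sF$ containing $F_1$. The symmetry $\xi\mapsto-\iota_*\xi$ gives those containing $F_2$.

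\textit{Step 2: $\sH\preceq0$.}

The form $a_0(r_2)^2\Imag(\bar\zeta d\zeta)\wedge\omega_2$ has differential $2a_0(r_2)^2\varpi_{d\zeta}\wedge\omega_2$. For fixed $z_2$ the function $\zeta$ is complex linear in $y$, so Equation \ref{eq:slices} applies. The other term of $\sH$ follows by applying $\jmath$.

\textit{Step 3: $u\sZ\preceq C(\sF+\sH)$.}

Consider the form
$$a_0(R)^2H\,r_2dr_2\wedge\omega_1,\qquad H:=R^{-8}r_2^2\Imag(F_1\bar F_2\bar z_2^2).$$
Differentiating the factor $\bar z_2^2$ produces
$$2a_0^2r_2^2\Real(F_1\bar F_2\bar z_2^2)\vol=a_0^2r_2^4(u-|F_-|^2)\vol .$$
Differentiating $F_1$ and $F_2$ produces $O(\sqrt{u\sF\sZ})$. We have $|H|\lesssim r_2^4\sqrt u\,|F_-|$. So, by Equation \ref{eq:dR}, differentiating the functions of $R$ produces
$$O\big(r_2^4\sqrt u\,|F_-|\sqrt{(\sF+\sZ)\sZ}\big).$$
Now $|F_-|\lesssim|\zeta|$. Equations \ref{eq:Z} and \ref{eq:zetaZ} thus give $r_2^4u\sZ\preceq\delta u\sZ+C_\delta(\sF+\sH)$ for any $\delta>0$. Adding the image of this inequality under $\jmath$, we get
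$$r^4u\sZ\preceq\delta u\sZ+C_\delta(\sF+\sH).$$

Next consider the form
$$a_0(R)^2u\,\big(\Imag(\bar z_1dz_1)\wedge\omega_2+\Imag(\bar z_2dz_2)\wedge\omega_1\big).$$
By Equation \ref{eq:dR} its differential is $4a_0^2u\vol+O(\sqrt{u\sF\sZ}+r^2u\sZ)$. So $u\sZ\preceq C(\sF+r^2u\sZ)$. The claim follows on using $Cr^2\leq\frac12+C'r^4$ and then choosing $\delta$ small.

\textit{Step 4: $u\sY\preceq C(\sF+u\sZ)$.}

Consider the form
$$a_0(R)^2u\,\big(\Imag(\bar y_1dy_1)\wedge(\omega_1+\omega_2)+\Imag(\bar y_2dy_2)\wedge(\omega_2-\omega_1)\big).$$
By Equation \ref{eq:slices}, differentiating the bracket produces at least $c\,u\sY-Ce'$. By Equation \ref{eq:dR} the other terms are $O(\sF+u\sZ)$.

Steps 3 and 4 give $u(\sZ+\sY)\preceq C(\sF+\sH)$. Combining this with Steps 1 and 2, for $\delta$ small, proves $\sD\preceq0$.
\end{proof}

\begin{remark}
Step 3 uses both quadrics. A single quadric cone $\{F_1=0\}$ has the smoothings $\{F_1=\mathrm{const}\}$, which decay at exactly the critical rate for a Hardy inequality; cf.\ \cite{dimlerlee}. Steps 2 and 3 exploit the fact that the smoothings of the two quadrics move the branch planes in incompatible ways.
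\end{remark}

\section{Calibrating the conifold}\label{s:calibration}

\subsection{The construction}
Orient $M$ so that $\varphi|_M>0$; the proof of the next lemma shows that this is possible. At each point of $M$ let $\nu$ be the simple unit 4-form dual to the tangent plane. For $Y\in\R^8$ define the 3-form
$$S(Y):=i_Y(\nu-\varphi)|_M.$$
Since $M$ is minimal, $S(Y)$ is closed when $Y$ is constant. Let $S_k$ be the forms corresponding to the Euclidean coordinates $\mathsf x^k$, and set $e_M:=e(TM)$. Then $\sum d\mathsf x^k\wedge S_k=4e_M\vol_M$.

\begin{lemma}\label{l:stress}
We have $e_M\lesssim a^4$ and $|S(Y)|\lesssim a^3\lambda^{-1/2}|Y|$. If $Y\in\C^2\times\{0\}$ then $|S(Y)|\lesssim a^4\lambda^{-1/2}|Y|$.
\end{lemma}
\begin{proof}
We work at a point of the octant. Use the linear coordinates $z_j=z_j'+iz_j''$, together with the real and imaginary parts $v',v''$ of $(w_1+w_2)/\sqrt2$ and $\zeta',\zeta''$ of $(w_1-w_2)/(i\sqrt2)$. With $c_j:=2r_j/W_j$ set
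\begin{align*}
t_j&:=c_jdz_j'+s_jdv', & t_j'&:=-s_jdz_j'+c_jdv',\\
o_1&:=c_1dz_1''+s_1dv'', & o_1'&:=-s_1dz_1''+c_1dv'',\\
o_2&:=c_2dz_2''+s_2d\zeta', & o_2'&:=-s_2dz_2''+c_2d\zeta'.
\end{align*}
Then
$$\Omega_1=t_1\wedge o_1+t_1'\wedge o_1'+d\zeta'\wedge d\zeta'',\qquad\Omega_2=t_2\wedge o_2+t_2'\wedge o_2'+dv''\wedge d\zeta''.$$

Identify vectors and covectors. The cone $\{b=\mathrm{const}\}$ through our point has tangent space spanned by $t_1,t_2,o_1,o_2$, and $t_1\cdot t_2=\kappa$. Its unit normals are $o_1'$, $o_2'$, $d\zeta''$ and $n:=\nabla b/|\nabla b|$. On this tangent space:
\begin{itemize}
\item $\varphi$ takes the value $\sqrt{1-\kappa^2}$;
\item the contractions of $\varphi$ with $n$ and with $d\zeta''$ vanish;
\item the contraction with $o_1'$ is $\pm t_1'\wedge t_2\wedge o_2$, which is $O(\kappa s_2)$;
\item similarly, the contraction with $o_2'$ is $O(\kappa s_1)$.
\end{itemize}
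The $z$-component of $o_j'$ has length $s_j$, and that of $n$ is $O(s_1+s_2)$.

The tangent space of $M$ is obtained by a rotation of $\R^3$ through the angle $\arctan\sqrt q=O(a^3)$. This changes each of the above contractions and components by $O(a^3)$, and gives $e_M=1-\sqrt{(1-\kappa^2)/(1+q)}$. For tangent $Y$ we have $S(Y)=e_M\,i_Y\vol_M$. The estimates now follow from $\kappa\lesssim a^2$ and $s_j\lesssim a\lambda^{-1/2}$.
\end{proof}

Fix thin open conical neighbourhoods $U'\subset U$ of $\cone$. Fix a dilation-invariant cut-off function $\chi$, supported in $U$ and equal to $1$ on $U'$. Let $\psi=\psi(r_1/r_2)$ equal $1$ for $r_1\leq r_2/4$ and $0$ for $r_1\geq r_2/2$.

\begin{definition}
We define a retraction $\Pi:U\to\cone$ as follows. Where $r_1\leq r_2$, the image $\Pi(z,y)$ is the point of $\cone$ with coordinates
$$(\psi v+(1-\psi)v_0,\ z_2),$$
where $v_0$ is the square root of $2z_1r_2$ nearest to $v$. Where $r_2\leq r_1$ we use the symmetric definition. Near $r_1=r_2$ both are the vertical projection.

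We extend $a$ off $\cone$ by $\log a:=\chi\log(a\circ\Pi)+(1-\chi)\log a_0(R)$, and set
$$\Psi(z,y):=(z,ay).$$
\end{definition}

At each point we use the identification $(dz,a\,dy)$ of Section \ref{s:hardy}, with this value of $a$. By Theorem \ref{thm:minimal}, $|d\log a|\lesssim a/R$ in the corresponding norm. Hence $d\Psi=\mathrm{Id}+O(a^2)$. The map $\Psi$ preserves the rays in each $y$-fibre and is monotone on them. It is therefore a diffeomorphism between punctured neighbourhoods of the origin, taking $\cone$ to $M$. We use it to regard the $S_k$ as forms on $\cone$.

Define
\begin{align*}
\Theta_0&:=\chi\sum_k\big(\Psi^k-\tfrac34\Psi^k\circ\Pi\big)\,\Pi^*S_k,\\
\Theta_2&:=\Theta'+\jmath^*\Theta',\qquad\Theta':=-\chi\psi\,a_0(r_2)^2\,\omega_1\wedge\Real\Big(\bar\zeta\Big(dv-\frac{v\,dr_2}{2r_2}\Big)\Big).
\end{align*}
Here we take $\chi$ to be $\jmath$-invariant. On $U'$, with $V:=\Psi-\Psi\circ\Pi$,
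\begin{equation}\label{eq:dTheta}
d\Theta_0=\Pi^*(e_M\vol_M)+\sum_kdV^k\wedge\Pi^*S_k .
\end{equation}
Since $d\Psi=d(\Psi\circ\Pi)+dV$, the right hand side is the expansion of $e(\Psi_*\xi)$ to first order in $dV|_\xi$. Thus the function
$$\E:=e(\Psi_*\xi)-d\Theta_0(\xi)$$
vanishes to first order at the pairs (point, plane) for which $dV|_\xi=0$ and $\Pi_*\xi$ is positively oriented. This includes the tangent planes of $\cone$.

\begin{prop}\label{prop:calibration}
There are constants $\epsilon_1,\epsilon_2>0$ such that, for $b_*$ large, the form
$$\Phi:=\Psi^*\varphi+d(\Theta_0-\epsilon_1\Theta_1-\epsilon_2\Theta_2)$$
satisfies $\Phi(\xi)\leq|\Psi_*\xi|$ for all simple $\xi$ at all points of $\{z_1z_2\neq0,\ R<1/2\}$. Equality holds on the tangent planes of $\cone$.
\end{prop}

The equality follows from Equation \ref{eq:dTheta}, since $\Theta_1$ and $\Theta_2$ vanish on $\cone$. By Proposition \ref{prop:hardy}, the inequality follows from
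\begin{equation}\label{eq:goal}
\E+\epsilon_1(\sD-Ce')+\epsilon_2\,d\Theta_2(\xi)\geq0 .
\end{equation}
We prove this in three cases, working at $R=1$. In each case we take $\epsilon_1$ small, then $\epsilon_2$ small compared to $\epsilon_1$, then $b_*$ large. We call $U'\cap\{1/4\leq r_1/r_2\leq4\}$ the \textit{middle region}.

\subsection{First case: planes far from the cone}
Let $|\xi|=1$ and set $A:=a^2+1-\vol(\xi)$. The restriction of $a\,dy$ to $\xi$ has squared norm $O(1-\vol(\xi))$, so $\sZ+\sY\lesssim A$. Conversely $\varphi(\xi)\leq\vol(\xi)+\sY$, so
\begin{equation}\label{eq:A}
1-\vol(\xi)\leq e+\sY,\qquad A\lesssim e+\sZ+\sY .
\end{equation}

We claim that $A\lesssim\sD+e$ in each of the following situations.

(i) \textit{The point lies outside $U'$.} If $u$ is bounded below, this is Equation \ref{eq:A}. Otherwise the point is near $\cone'$ and away from the branch planes, so $r_2$, $|\zeta|$, $|y_1|$, $|y_2|$ are bounded below. Equations \ref{eq:zetaZ} and \ref{eq:dR} then give $\sZ+\sY\lesssim\sD+e'$.

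(ii) \textit{The point lies in the middle region and $1-\vol(\xi)\geq C_2a^2$}, for a large constant $C_2$. Indeed Equation \ref{eq:dR} gives $\sY\lesssim\sF+a^2$ there.

We now estimate the terms of Equation \ref{eq:goal}. Where $r_1\leq r_2$, the metric of $M$ is comparable to $\lambda|dv|^2+|dz_2|^2$. So a unit 3-form on $M$ has coefficients $O(\sqrt\lambda)$ in the coordinates $(v,z_2)$. The $w$-components of $\Psi$ and their first derivatives in $(z,y)$ are $O(a)$. By Lemma \ref{l:stress}, the coefficients of $d\Theta_0$ in the coordinates $(z,y)$ are therefore $O(a^4)$.

Locally $\Pi$ preserves $z_1$ or $z_2$, so each term of $d\Theta_0$ contains at most three factors $dy$. Thus
$$|d\Theta_0(\xi)|\lesssim a^4(1+\sqrt A/a)^3\lesssim aA .$$
The form $d\Theta_2$ is a sum of terms $\omega_j\wedge\beta$, where $\beta$ has coefficients $O(a^2)$. So $|d\Theta_2(\xi)|\lesssim A$.

Finally $\sqrt e$ is Lipschitz on the Grassmannian, because $e$ is smooth and non-negative. Hence $e(\Psi_*\xi)\geq ce-Ca^4$. Since $e'\leq4e$, Equation \ref{eq:goal} follows in situations (i) and (ii).

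\subsection{Second case: small slopes in the middle region}
Assume the point lies in the middle region and $1-\vol(\xi)\leq C_2a^2$. Then $\xi$ is a graph $dy=P\,dz$ with $|P|\lesssim1$. We normalize $\vol(\xi)=1$. Let $y_0(z)$ be the nearby sheet of $\cone$ and $P_0$ its slope. Set
$$\sN:=a^2(|y-y_0|^2+|P-P_0|^2).$$
Since $F_k=(y_k-y_{0,k})(y_k+y_{0,k})$, we have $\sD\gtrsim\sN$. The form $\Theta'$ is a multiple of $\zeta$ times a 3-form whose restriction to $\cone$ vanishes. Hence $|d\Theta_2(\xi)|\lesssim\sN$.

Let $E(P)$ be the defect of the graph $dw=P\,dz$. Then $E=E_2+O(|P|^4)$, where $E_2$ is a non-negative quadratic form which vanishes on the slopes of shears. The slope $P_0$ is of this type. So $E_2(P)=E_2(P-P_0)$, and Lemma \ref{l:defect} gives
$$e'(\xi)\lesssim E(a(P-P_0))\lesssim a^2E_2(P)+a^2\sN .$$

By Theorem \ref{thm:minimal} (3), the slope of $M$ is $aP_0+O(a^3)$ and that of $\Psi_*\xi$ is $aP+O(a^3)$. The error bounds hold with all derivatives. For $Y$ in the $w$-directions the coefficients of $S(Y)$ are the first derivatives of $E$, hence $O(a^3)$. For $Y$ in the $z$-directions they are combinations of $E$ and of the slope times these derivatives, hence $O(a^4)$. Again these bounds hold with all derivatives.

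It follows that, for fixed $z$, the function $\E-a^2E_2(P)$ of $(y,P)$ is $O(a^4)$ in $C^2$. It vanishes to first order at $(y_0,P_0)$, so
$$\E\geq a^2E_2(P)-Ca^2\sN .$$
Equation \ref{eq:goal} follows.

\subsection{Third case: near the branch planes}
By symmetry we may assume the point lies in $U'\cap\{r_1<r_2/4\}$. Here $\Pi$ keeps $(v,z_2)$ fixed and $a$ depends only on $(v,z_2)$. We evaluate $\lambda$ at the image under $\Pi$, so $\lambda\approx|v|^2+a^2$. Set
$$\hat\zeta:=a\zeta,\qquad\alpha_+:=a\Big(dv-\frac{v\,dr_2}{2r_2}\Big)-\hat\zeta\,d\theta_2,\qquad\alpha_-:=a\,d\zeta .$$
A direct computation gives
\begin{equation}\label{eq:frame}
\begin{aligned}
a\,dy_1&=\frac{e^{i\theta_2}}{\sqrt2}\Big(\alpha_++i\alpha_-+\frac{av\,dz_2}{2z_2}\Big),\\
a\,dy_2&=\frac{e^{-i\theta_2}}{\sqrt2}\Big(\alpha_+-i\alpha_-+\frac{av\,d\bar z_2}{2\bar z_2}\Big),\\
d\Gamma&=dz_1-\frac v{ar_2}(\alpha_++\hat\zeta\,d\theta_2).
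\end{aligned}
\end{equation}
Omitting the last term in each of the first two lines defines a new identification of the tangent space with $\C^4$. Let $\xi^\sharp$ be the image of $\xi$, normalized by $|\xi^\sharp|=1$, and set $e^\sharp:=e(\xi^\sharp)$. The two identifications differ by a shear of size $O(a\sqrt\lambda)$, so Lemma \ref{l:defect} gives
\begin{equation}\label{eq:esharp}
e'(\xi)\lesssim e^\sharp .
\end{equation}

In the new frame $\varphi=\Omega_1\wedge\omega_2+\omega_1\wedge\Real(\alpha_+\wedge\bar\alpha_-)$. Let $\cZ\simeq\C P^1$ be the set of products of the $z_2$-plane with a complex line in $\{dz_2=\alpha_-=0\}$. The function $e$ vanishes on $\cZ$. The plane $\tau:=\{dz_1=v\alpha_+/(ar_2),\ \alpha_-=0\}$ belongs to $\cZ$. Set
$$n:=\dist(\xi^\sharp,\cZ),\qquad\sN:=|\hat\zeta|^2+n^2+\lambda\dist(\xi^\sharp,\tau)^2 .$$

\begin{lemma}\label{l:excess}
$|\E-e^\sharp|\lesssim a\sN$.
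\end{lemma}
\begin{proof}
Fix $(v,z_2)$. The displacement $V$ has $z_1$-component $\Gamma$ and $z_2$-component $0$. Its $w$-component is $\hat\zeta$ times a unit vector depending on $\theta_2$. So $G:=\E-e^\sharp$ does not depend on $\Gamma$, and we regard it as a function of $(\hat\zeta,\xi^\sharp)$. It vanishes to first order at $(0,\tau)$, because $dV|_\tau=0$ there. We claim that, with $\cZ_0:=\{0\}\times\cZ$,
\begin{equation}\label{eq:negligible}
\|G\|_{C^2}\lesssim a,\qquad\|\nabla G\|_{C^1(\cZ_0)}\lesssim a\sqrt\lambda,\qquad\|G\|_{C^2(\cZ_0)}\lesssim a\lambda .
\end{equation}

By Equation \ref{eq:frame} and Theorem \ref{thm:minimal} (2), $\Psi_*\xi=(\mathrm{Id}+N(\hat\zeta))\xi^\sharp$. Here $N$ is a polynomial of degree at most two in $\hat\zeta$ and its conjugate, with coefficients $O(a)$ and with $N(0)=O(a\sqrt\lambda)$. On the Grassmannian, $e$ and its first derivatives vanish along $\cZ$. So $e(\Psi_*\xi)-e^\sharp$ satisfies the bounds \ref{eq:negligible}.

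It remains to consider the terms of Equation \ref{eq:dTheta}. In the new frame $dv=O(1/a)$. So the pull-back under $\Pi$ of any unit form on $M$ is $O(\lambda/a^2)$, while $d\Gamma=O(\sqrt\lambda/a)$. Lemma \ref{l:stress} gives the following bounds.
\begin{itemize}
\item The term $\Pi^*(e_M\vol_M)$ is $O(a^2\lambda)$.
\item The terms containing $d\Gamma$ are $O(\sqrt\lambda\,a^{-1}\cdot a^4\lambda^{-1/2}\cdot\lambda a^{-2})=O(a\lambda)$.
\item The terms coming from the $w$-component of $V$ are $O(a^3\lambda^{-1/2}\cdot\lambda a^{-2})=O(a\sqrt\lambda)$. They vanish on $\cZ_0$.
\end{itemize}
These terms are linear in $\xi^\sharp$ and polynomial in $\hat\zeta$, and the bounds hold for their coefficients. They therefore hold for derivatives too. This proves Equation \ref{eq:negligible}.

Now expand $G$ in the directions normal to $\cZ_0$, then expand the first two terms along $\cZ_0$ around $(0,\tau)$. With $n':=n+|\hat\zeta|$ and $d:=\dist(\xi^\sharp,\tau)$ we obtain
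$$|G|\lesssim a\lambda d^2+a\sqrt\lambda\,d\,n'+a\,n'^2\lesssim a\sN.\qedhere$$
\end{proof}

\begin{lemma}\label{l:strict}
$d\Theta_2(\xi)\geq c\sN-C(e^\sharp+\sD)$.
\end{lemma}
\begin{proof}
First assume $n$ is small. Then the slice $\xi\llcorner\omega_2$ has norm close to one, and lies within $O(n)$ of a complex line in $\{dz_2=\alpha_-=0\}$. So $\|dv\|_2+\|dz_1\|_2\gtrsim1$, and Equation \ref{eq:zeta} gives $|\hat\zeta|^2\lesssim\sD$.

Equation \ref{eq:Fpm} gives $a^2\|d\Gamma\|_2^2\lesssim\sD$. On $\{dz_2=\alpha_-=0\}$ the covector $a\,d\Gamma$ has norm $\approx\sqrt\lambda$, and its kernel is the line defining $\tau$. Therefore
\begin{equation}\label{eq:control}
|\hat\zeta|^2\lesssim\sD+a^2n^2,\qquad\lambda\dist(\xi^\sharp,\tau)^2\lesssim\sD+n^2 .
\end{equation}
If $n$ is not small these inequalities are trivial.

Next set $\sigma:=\xi^\sharp\llcorner\omega_2$ and $\beta:=\omega_1\wedge\Real(\alpha_+\wedge\bar\alpha_-)$. Then
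$$e^\sharp+\beta(\xi)=(1-|\sigma|)+(|\sigma|-\Omega_1(\sigma)).$$
The first bracket controls the squared distance of $\xi^\sharp$ from the planes containing the $z_2$-plane. The second controls that of $\sigma$ from the complex lines. Since $\|\alpha_-\|_2^2\lesssim\sH$, we obtain
\begin{equation}\label{eq:beta}
\beta(\xi)\geq cn^2-e^\sharp-C\sD .
\end{equation}

Finally, $(a/a_0(r_2))^2d\Theta_2-\beta$ is a combination, with coefficients $O(|\hat\zeta|)$, of the forms
$$\omega_1\wedge\alpha_-\wedge d\theta_2,\qquad\omega_1\wedge(\alpha_++\hat\zeta\,d\theta_2)\wedge dr_2$$
and their conjugates. These vanish on $\cZ$ when $\hat\zeta=0$. So the difference is $O(|\hat\zeta|(n+|\hat\zeta|))$ on $\xi$. The claim follows from Equations \ref{eq:control} and \ref{eq:beta}.
\end{proof}

By Equation \ref{eq:esharp} and Lemmas \ref{l:excess} and \ref{l:strict}, the left hand side of Equation \ref{eq:goal} is at least
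$$(1-C\epsilon_1-C\epsilon_2)e^\sharp+(\epsilon_1-C\epsilon_2)\sD+(c\epsilon_2-Ca)\sN\geq0 .$$
This completes the proof of Proposition \ref{prop:calibration}.

\section{Flat singular points of degree one}\label{s:main}

We now combine the previous sections to obtain our main result. Let $\mathbf B_t$ denote the ball of radius $t$ about the origin of $\R^8$, and let $\mathsf P_0:=\C^2\times\{0\}$.

\begin{theorem}\label{thm:main}
There is a 4-dimensional area-minimizing integral current $T$ in a ball of Euclidean $\R^8$, without boundary in the ball, with the following properties.
\begin{enumerate}
\item The origin is the only singular point of $T$. Elsewhere $T$ is a connected embedded real analytic submanifold of multiplicity one.
\item The unique tangent cone of $T$ at the origin is $2[\![\mathsf P_0]\!]$.
\item As $t\to0$,
$$\sup_{\operatorname{spt}T\cap\mathbf B_t}\dist(\cdot,\mathsf P_0)\sim t\sqrt{\frac\pi{\log(1/t)}}.$$
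\item For all small $t$ and every oriented 4-plane $\mathsf P$,
$$t^{-4}\int_{\mathbf B_t}|\vec T-\vec{\mathsf P}|^2\,d\|T\|\geq\frac c{\log(1/t)}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $b_*$ large and let $T$ be integration over $M$. By Equation \ref{eq:area} its mass in $\mathbf B_t$ is $O(t^4)$. A cut-off argument then shows that $T$ has no boundary at the origin.

Choose $t_0$ so that $\mathbf B_{2t_0}\setminus\{0\}\subset\Psi(\{R<1/2\})$. Transport the form $\Phi$ of Proposition \ref{prop:calibration} to this ball via $\Psi$. It has comass at most one. It is continuous and weakly closed outside $\{z_1z_2=0\}$. This set has codimension two, so it can be cut off by functions whose gradients tend to zero in $L^1$. Hence $\Phi$ is weakly closed on the whole ball.

Its mollifications $\Phi_\delta$ are thus smooth closed forms of comass at most one near $\overline{\mathbf B}_{t_0}$. They converge to $\Phi$ almost everywhere on $M$. Let $T_0$ be the restriction of $T$ to $\mathbf B_{t_0}$, and let $T'$ be any integral current with $\partial T'=\partial T_0$. Nearest-point projection does not increase mass, so we may assume $T'$ is supported in $\overline{\mathbf B}_{t_0}$. Then
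$$\mathbf M(T_0)=\lim_{\delta\to0}T_0(\Phi_\delta)=\lim_{\delta\to0}T'(\Phi_\delta)\leq\mathbf M(T').$$
So $T_0$ is area-minimizing.

On $M$ we have $\rho^2=2a^2r_1r_2\leq a^2r^2$, with equality when $r_1=r_2$. Statement (3) follows from Theorem \ref{thm:minimal} (4). In particular every tangent cone is supported in $\mathsf P_0$. The projection of $M$ to $\mathsf P_0$ has degree two, which gives (2). The density is thus $2$ at the origin and $1$ elsewhere, so the origin is singular. This gives (1).

Over $\{1/4\leq r_1/r_2\leq4\}$ the two sheets of $M$ have slopes $\pm aP_0+O(a^3)$, with $|P_0|\approx1$. At each point at least one of them makes an angle $\gtrsim a$ with any given plane. This gives (4).
\end{proof}

\begin{corollary}\label{cor:degree}
For all $m\geq4$ and $n\geq4$ there is an $m$-dimensional area-minimizing integral current in a ball of $\R^{m+n}$ whose singular set is an $(m-4)$-dimensional disc of flat singular points, all of density two and singularity degree one.
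\end{corollary}
\begin{proof}
Take $T\times[\![\R^{m-4}]\!]$ in $\R^{m+4}\subseteq\R^{m+n}$. It is calibrated by the product of $\Phi$ with the volume form of $\R^{m-4}$. By \cite{ds} the singularity degree at a flat singular point is at least one, and if it is greater than one then the excess decays like a positive power of the radius. Theorem \ref{thm:main} (4) excludes this.
\end{proof}

\begin{remark}
After dividing $w$ by $a_0(t)$, the rescalings of $T$ converge to the two-valued map $\pm(\sqrt{z_1z_2},\sqrt{z_1\bar z_2})$, whose graph is $\cone$. This map is homogeneous of degree one. Each component alone defines a complex cone. The interaction of the two components produces the term $f_0$ in Equation \ref{eq:main}.
\end{remark}

\begin{remark}
Points of degree one do not occur when $m\leq2$ or $n=1$. Corollary \ref{cor:degree} leaves open dimension three, and codimensions two and three.
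\end{remark}

\end{document}
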